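\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\1}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Markov chains in smooth Banach spaces:\\ sharp constants and the failure of the converse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Naor, Peres, Schramm and Sheffield proved that a Banach space with modulus of smoothness of
power type $2$ has Markov type $2$. We find the optimal form of their theorem: the Markov type
$2$ constant is at most the $2$-smoothness constant. We also prove their conjecture that for
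$1<q\le 2\le p<\infty$, Lipschitz maps from subsets of $L_p$ to $L_q$ extend with loss at most
$\sqrt{(p-1)/(q-1)}$, and we show that the best loss has order $\sqrt p$ uniformly in
$q\in[1,2]$. Finally, we show that smoothness of power type $2$ is far from necessary: for every
$q>1$ there is a Banach space of Markov type $2$ with no equivalent norm whose modulus of
smoothness has power type $q$. Thus, although Markov type detects superreflexivity, it does not
characterize smoothness of power type $p$ for any $p\in(1,2]$.
\end{abstract}

\section{Introduction}

Markov type measures how fast a reversible random walk can spread in a metric space. Throughout,
a \emph{chain} is a Markov chain $\{Z_t\}_{t\ge0}$ on a finite set $\Omega$, whose initial
distribution $\pi>0$ and transition matrix $P$ satisfy $\pi(x)P(x,y)=\pi(y)P(y,x)$.

\begin{definition}[Ball~\cite{ball}]
The \textbf{Markov type $p$ constant} $M_p(X)$ of a metric space $(X,d)$ is the infimum of those
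$M$ for which
$$\E\,d(f(Z_t),f(Z_0))^p\le M^p\,t\,\E\,d(f(Z_1),f(Z_0))^p$$
holds for all chains, all $f:\Omega\to X$ and all $t\ge 1$. If it is finite, $X$ has Markov
type $p$.
\end{definition}

Write $S_2(X)$ and $K_2(X)$ for the $2$-smoothness and $2$-convexity constants of a Banach space
(see Section~\ref{sec:background}). Write $e(X,Y)$ for the infimum of those $L$ such that every
$1$-Lipschitz map from a subset of $X$ to $Y$ has an $L$-Lipschitz extension to $X$. The main
theorem of Naor, Peres, Schramm and Sheffield~\cite{NPSS} is the bound $M_2(X)\le 4S_2(X)$. With
Ball's extension theorem it gives $e(X,Y)\le 24\,S_2(X)K_2(Y)$. They conjectured
\cite[Section~8, item~4]{NPSS} that the factor $24$ can be dropped. We prove this, and remove the
factor $4$ as well.

\begin{theorem}\label{thm:sharp}
For all Banach spaces $X$ and $Y$,
$$M_2(X)\le S_2(X)\qquad\text{and}\qquad e(X,Y)\le S_2(X)\,K_2(Y).$$
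In particular, for $1<q\le2\le p<\infty$,
$$M_2(L_p)\le\sqrt{p-1}\qquad\text{and}\qquad e(L_p,L_q)\le\sqrt{\frac{p-1}{q-1}}.$$
The two general bounds are optimal: for all $S,K\ge1$ there are spaces $X,Y$ with
$M_2(X)=S_2(X)=S$, $K_2(Y)=K$ and $e(X,Y)=SK$.
\end{theorem}

The case $p=q=2$ is Kirszbraun's theorem. As $q\to1$ the bound on $e(L_p,L_q)$ diverges, but
Naor~\cite{naor-deholder} recently showed that $e(L_p,L_q)=O(\sqrt{p\log p})$ for all
$1\le q\le 2\le p$. He suggested that the logarithm is unnecessary, and this is so.

\begin{theorem}\label{thm:Lq}
If $1\le q\le2$, then $e(X,L_q)\le10\,S_2(X)$ for every Banach space $X$. There is a universal
constant $c>0$ such that for all $1\le q\le 2\le p<\infty$,
$$c\sqrt p\le e(L_p,L_q)\le 10\sqrt{p-1}.$$
\end{theorem}

Since equality can hold in $M_2(X)\le S_2(X)$, one might hope that Markov type $2$ is
\emph{equivalent} to smoothness of power type $2$ after renorming. A qualitative converse does
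hold. Answering a question from~\cite{naor-ribe}, OpenAI~\cite{openai-type} proved that every
Banach space of Markov type $p>1$ is superreflexive. By Pisier's theorem~\cite{pisier}, such a
space can be renormed to have modulus of smoothness of power type $q$ for \emph{some} $q>1$.
Our last result shows that $p$ gives no further information about $q$.

\begin{theorem}\label{thm:converse}
\begin{enumerate}
\item[(a)] For every $q\in(1,2]$ there is a Banach space that has Markov type $2$, and indeed
Markov type $p$ for all $p\in[1,2]$, but has no equivalent norm with modulus of smoothness of
power type $q$.
\item[(b)] For every $\e>0$ there is a Banach space $X$ with $M_2(X)\le1+\e$ that has no
equivalent norm with modulus of smoothness of power type $2$.
\end{enumerate}
\end{theorem}

By~\cite{openai-type}, no single space can serve for all $q$ in (a). The spaces are explicit.
By Ball's theorem, they satisfy $e(X,Y)<\infty$ whenever $K_2(Y)<\infty$. Thus the Markov type
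theorem and the extension theorem of~\cite{NPSS} both hold on a strictly larger class of Banach
spaces than the isomorphs of $2$-smooth spaces.

Section~\ref{sec:background} contains the background and describes earlier work.
Section~\ref{sec:smooth} proves the sharp Markov type inequality, in a form that also applies to
excursions. Section~\ref{sec:extension} deduces Theorems~\ref{thm:sharp} and~\ref{thm:Lq}.
Section~\ref{sec:trees} proves Theorem~\ref{thm:converse}, and does not use
Section~\ref{sec:extension}. Open problems are collected in Section~\ref{sec:discussion}.

\section{Smoothness and convexity; the extension and renorming problems}\label{sec:background}

Banach spaces are nonzero and real. The complex spaces of Section~\ref{sec:trees} are regarded as
real spaces. For $1<q\le2$, let $S_q(X)$ and $K_2(X)$ be the least $S,K\in[1,\infty]$ such that
for all $x,y\in X$,
\begin{align}
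\|x+y\|^q+\|x-y\|^q&\le2\|x\|^q+2S^q\|y\|^q,\label{eq:smooth}\\
\|x+y\|^2+\|x-y\|^2&\ge2\|x\|^2+2K^{-2}\|y\|^2.\label{eq:convex}
\end{align}
We use the following facts from Ball, Carlen and Lieb~\cite{BCL}. The modulus of smoothness of
$X$ has power type $q$ if and only if $S_q(X)<\infty$. We have $S_2(X^*)=K_2(X)$. Finally,
$S_2(L_p)\le\sqrt{p-1}$ and $K_2(L_q)\le1/\sqrt{q-1}$ for $1<q\le2\le p<\infty$.

Johnson and Lindenstrauss~\cite{JL} asked for a non-linear version of Maurey's extension theorem.
Ball~\cite{ball} proved that $e(X,Y)\le6M_2(X)K_2(Y)$. His proof reduces extension, by duality,
to an inequality for weighted graphs, which he verifies by averaging along a Markov chain. We keep
both ideas. The difference is that we never pass through walks of a fixed length. We run the walk
until it returns to the set where the map is defined, and prove the smoothness and convexity
estimates directly for these excursions, with no loss in either.

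The proof in~\cite{NPSS} writes the displacement of a chain in terms of a forward and a backward
martingale, following Lyons and Zhang~\cite{LZ}; see also~\cite{NP,DLP}. Our
Lemma~\ref{lem:path} is a careful use of the same device.

The finiteness of $e(\ell_2,L_1)$ is due to Naor~\cite{naor-deholder}.
OpenAI~\cite{openai-cotype} proved that $\ell_1$ has metric Markov cotype $2$, which
by~\cite{MN-bary,NPSS} gives $e(L_p,\ell_1)=O(\sqrt p)$. Our proof of Theorem~\ref{thm:Lq} borrows
from both papers. Passing from $L_q$ to $L_{2q}$ through a snowflake embedding of the line is
in~\cite{naor-deholder}. The idea of applying a cubic with flat ends to the probabilities of cuts,
and controlling the result by a fourth power, is to our knowledge due to~\cite{openai-cotype}.

In the Ribe program~\cite{naor-ribe}, Rademacher type is characterized by Enflo type~\cite{IHV},
and convexity of power type $p$ by Markov convexity~\cite{MN-convexity}. Markov type was a natural
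candidate for smoothness. Spaces of Rademacher type $2$ with no uniformly smooth renorming were
constructed by James~\cite{james-type} and by Pisier and Xu~\cite{PX}, but
by~\cite{openai-type} they have no non-trivial Markov type. Our examples resemble the James tree
space~\cite{james-tree}. They contain martingales that move almost ballistically, and we show by
balayage that reversible chains cannot imitate these martingales.

\section{Markov chains and excursions in smooth normed spaces}\label{sec:smooth}

Put $C_q(X):=S_q(X)^q/(2^{q-1}-1)$. Note that $C_q(X)\ge1$ and $C_2(X)=S_2(X)^2$. The next lemma
is a variant of \cite[Lemma~3.1]{ball}. The point is that the last term in \eqref{eq:onestep}
involves $W$, rather than $W-\E W$.

\begin{lemma}\label{lem:onestep}
Let $x\in X$ and let $W$ be an $X$-valued random variable with finitely many values. Then
\begin{equation}\label{eq:onestep}
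\E\|x+W-\E W\|^q\le\|x\|^q+C_q(X)\,\E\|W\|^q.
\end{equation}
If $\ell$ is a subgradient of $\|\cdot\|^2$ at $x$, then for all $y\in X$,
\begin{equation}\label{eq:bregman}
\|x+y\|^2\ge\|x\|^2+\ell(y)+K_2(X)^{-2}\|y\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Assume $S:=S_q(X)<\infty$. Let $\ell$ be a subgradient of $\|\cdot\|^q$ at a point $z$, and put
$D(y):=\|z+y\|^q-\|z\|^q-\ell(y)\ge0$. By~\eqref{eq:smooth} we have
$D(y)\le D(y)+D(-y)\le2S^q\|y\|^q$, so $2^kD(2^{-k}y)\to0$. Applying \eqref{eq:smooth} to the pair
$z+y/2$, $y/2$ gives $D(y)\le2D(y/2)+2^{1-q}S^q\|y\|^q$. Iteration yields
$D(y)\le C_q(X)\|y\|^q$. Now take $z=x-\E W$:
$$\E\|z+W\|^q\le\|z\|^q+\ell(\E W)+C_q(X)\,\E\|W\|^q\le\|x\|^q+C_q(X)\,\E\|W\|^q.$$
For \eqref{eq:bregman}, take $q=2$ and $z=x$. Then \eqref{eq:convex} gives
$D(y)\ge2D(y/2)+\frac12K_2(X)^{-2}\|y\|^2$. Iterate, using $D\ge0$.
\end{proof}

A \emph{form} on $\Omega$ is a map $\omega:\Omega\times\Omega\to X$ with
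$\omega(y,x)=-\omega(x,y)$. The basic example is $\nabla f(x,y):=f(y)-f(x)$. Call a finite measure
$\n$ on finite paths $(z_0,\dots,z_T)$ in $\Omega$, with $T\ge1$, \emph{admissible} for $P$ if
\begin{enumerate}
\item[(i)] $\n$ is invariant under reversal of paths;
\item[(ii)] for $s\ge1$, the event $\{T>s\}$ is determined by $z_0,\dots,z_s$, and on this event
the conditional law of $z_{s+1}$ given $z_0,\dots,z_s$ is $P(z_s,\cdot)$.
\end{enumerate}
The law of $(Z_0,\dots,Z_t)$ is admissible.

\begin{lemma}\label{lem:path}
If $\n$ is admissible and $\omega$ is an $X$-valued form, then
$$\int\Bigl\|\sum_{s=0}^{T-1}\omega(z_s,z_{s+1})\Bigr\|^q d\n\le
\int\Bigl(\|\omega(z_0,z_1)\|^q+C_q(X)\sum_{s=1}^{T-1}\|\omega(z_s,z_{s+1})\|^q\Bigr)d\n.$$
\end{lemma}

\begin{proof}
Let $\bar\omega(x):=\sum_yP(x,y)\omega(x,y)$ and
$$U:=\omega(z_0,z_1)+\sum_{s=1}^{T-1}\bigl(\omega(z_s,z_{s+1})-\bar\omega(z_s)\bigr).$$
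Let $U'$ be the same function of the reversed path. The terms $\bar\omega(z_s)$ are the same in
$U$ and $U'$, and the other terms change sign. Hence
\begin{equation}\label{eq:fb}
\sum_{s=0}^{T-1}\omega(z_s,z_{s+1})=\frac{U-U'}2 .
\end{equation}
By convexity and (i), the left side of the lemma is at most $\int\|U\|^qd\n$. By (ii) we may apply
\eqref{eq:onestep} conditionally to each successive term of $U$, with $W=\omega(z_s,z_{s+1})$.
This bounds the $q$th moment of each partial sum of $U$ by the right side of the lemma. Fatou's
lemma finishes the proof.
\end{proof}

Applying the lemma to $\nabla f$ and the law of $(Z_0,\dots,Z_t)$ gives the following result. Its
case $q=2$ is the first assertion of Theorem~\ref{thm:sharp}.

\begin{theorem}\label{thm:markov}
For $1<q\le2$, every chain and every $f:\Omega\to X$,
$$\E\|f(Z_t)-f(Z_0)\|^q\le\bigl(1+(t-1)C_q(X)\bigr)\,\E\|f(Z_1)-f(Z_0)\|^q.$$
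In particular, $M_q(X)\le S_q(X)/(2^{q-1}-1)^{1/q}$.
\end{theorem}

\section{Extension along excursions and proofs of Theorems~\ref{thm:sharp} and~\ref{thm:Lq}}
\label{sec:extension}

Let $\mathcal P(B)\subseteq\R^B$ be the set of probability vectors on a finite set $B$. We say that
$Y$ has \emph{$K$-barycenters} if for every finite $B$ and every $f:B\to Y$ there is a map
$\beta:\mathcal P(B)\to Y$, with $\beta(\delta_b)=f(b)$ for $b\in B$, that has the following
property. For each $a\in B$ there are a function $\Psi_a:\mathcal P(B)\to\R$ and linear functionals
$\ell_{a,m}$ on $\R^B$, for $m\in\mathcal P(B)$, such that
$\Psi_a(\delta_b)=\|f(b)-f(a)\|^2$, $\ell_{a,\delta_a}=0$, and
\begin{equation}\label{eq:bary}
\Psi_a(m')\ge\Psi_a(m)+\ell_{a,m}(m'-m)+K^{-2}\|\beta(m')-\beta(m)\|^2
\qquad(m,m'\in\mathcal P(B)).
\end{equation}

\begin{prop}\label{prop:extension}
If $Y$ has $K$-barycenters and is $1$-complemented in $Y^{**}$, then $e(X,Y)\le S_2(X)K$.
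\end{prop}

\begin{proof}
Assume $L:=S_2(X)K<\infty$. Let $\emptyset\ne A\subseteq X$, let $f:A\to Y$ be $1$-Lipschitz, and
fix $a_0\in A$. It suffices to find, for every $\e\in(0,1)$ and every finite $V\subseteq X$
containing $a_0$, an $(L+\e)$-Lipschitz map $V\to Y$ that agrees with $f$ on $B:=V\cap A$. Indeed,
these maps are bounded at each point. We can take their pointwise weak$^*$ limit in $Y^{**}$ along
an ultrafilter, and project to $Y$.

Fix $V$ with $|V|\ge2$. Consider the arrays, indexed by pairs of points of $V$, that dominate
$(\|h(x)-h(y)\|^2)$ for some extension $h:V\to Y$ of $f|_B$. They form a convex, upward closed set.
We must show that its closure contains $(L^2\|x-y\|^2)$. If it does not, separation gives
symmetric weights $c(x,y)\ge0$, with $c(x,x)=0$, such that
\begin{equation}\label{eq:dual}
\inf_h\sum_{x,y}c(x,y)\|h(x)-h(y)\|^2>L^2\sum_{x,y}c(x,y)\|x-y\|^2.
\end{equation}
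After increasing the weights slightly, we may assume that $c(x,y)>0$ for $x\ne y$.

Put $c(x):=\sum_yc(x,y)$ and $P(x,y):=c(x,y)/c(x)$. An \emph{excursion} is a path
$(z_0,\dots,z_T)$ with $T\ge1$, $z_0,z_T\in B$ and $z_1,\dots,z_{T-1}\notin B$. Give it the weight
$$\n(z_0,\dots,z_T):=c(z_0)\prod_{s=0}^{T-1}P(z_s,z_{s+1})
=\prod_{s=0}^{T-1}c(z_s,z_{s+1})\Big/\prod_{s=1}^{T-1}c(z_s).$$
The two formulas show that $\n$ is admissible. The function
$x\mapsto c(x)^{-1}\int\#\{s<T:z_s=x\}\,d\n$ is finite, equals $1$ on $B$, and is $P$-harmonic off
$B$. It is therefore identically $1$. Consequently, for every $u:V\times V\to\R$,
\begin{equation}\label{eq:count}
\int\sum_{s=0}^{T-1}u(z_s,z_{s+1})\,d\n=\sum_{x,y}c(x,y)u(x,y).
\end{equation}

Let $p_x\in\mathcal P(B)$ be the hitting distribution of $B$ for the walk started at $x$, so that
$p_b=\delta_b$ for $b\in B$. Define the extension $h(x):=\beta(p_x)$. Along an excursion, sum
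\eqref{eq:bary} over $s<T$, with $a=z_0$, $m=p_{z_s}$ and $m'=p_{z_{s+1}}$. The linear term
vanishes for $s=0$. For $1\le s<T$ it has conditional mean zero, since $x\mapsto p_x$ is harmonic
off $B$. Integrating and using \eqref{eq:count}, we get
$$\sum_{x,y}c(x,y)\|h(x)-h(y)\|^2\le K^2\int\|f(z_T)-f(z_0)\|^2d\n\le K^2\int\|z_T-z_0\|^2d\n.$$
By Lemma~\ref{lem:path} for the form $\omega(x,y)=y-x$, and \eqref{eq:count} again, the last
integral is at most $S_2(X)^2\sum_{x,y}c(x,y)\|x-y\|^2$. This contradicts \eqref{eq:dual}.
\end{proof}

If $K_2(Y)<\infty$, then $Y$ is uniformly convex and hence reflexive. It has
$K_2(Y)$-barycenters: take $\beta(m):=\sum_bm(b)f(b)$ and $\Psi_a(m):=\|\beta(m)-f(a)\|^2$, and use
\eqref{eq:bregman}. This proves the upper bounds in Theorem~\ref{thm:sharp}. Since $L_q$ is
$1$-complemented in its bidual, also for $q=1$, the upper bounds in Theorem~\ref{thm:Lq} follow
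from the next lemma.

\begin{lemma}\label{lem:Lq}
For $1\le q\le2$, the space $L_q=L_q[0,1]$ has $10$-barycenters.
\end{lemma}

\begin{proof}
Let $\psi(u):=3u^2-2u^3$. For $m\in\mathcal P(B)$, $\xi\in[0,1]$ and $r\in\R$, put
$$u_m(\xi,r):=\sum_{b\in B}m(b)\1_{\{f(b)(\xi)>r\}},\qquad
\beta(m)(\xi):=\int_\R\bigl(\psi(u_m(\xi,r))-\1_{\{r<0\}}\bigr)dr.$$
The value $\beta(m)(\xi)$ lies between the least and the greatest of the numbers $f(b)(\xi)$. Hence
$\beta(m)\in L_q$ and $\beta(\delta_b)=f(b)$.

Fix $a\in B$. Let $|\cdot|$ be the norm of $H:=L_2(\R,dr)$, and put
$$\Psi_a(m):=\|u_m-u_{\delta_a}\|_{L_{2q}(H)}^4.$$
Since $|u_{\delta_b}-u_{\delta_a}|^2$ is the absolute value of $f(b)-f(a)$, we have
$\Psi_a(\delta_b)=\|f(b)-f(a)\|_q^2$. The function $\Psi_a$ is differentiable. Let $\ell_{a,m}$ be
its derivative at $m$, which vanishes for $m=\delta_a$.

Given $m$ and $m'$, put $D:=u_{m'}-u_m$, $G_\tau:=u_m-u_{\delta_a}+\tau D$ and
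$k(\tau):=\bigl\|\,|G_\tau|\,|D|\,\bigr\|_q$. For $u\in[0,1]$ we have
$0\le\psi'(u)\le6\min\{u,1-u\}$, and $u_{\delta_a}$ takes only the values $0$ and $1$.
Differentiating along the segment from $m$ to $m'$, and using Cauchy--Schwarz in $r$, we find
$$\|\beta(m')-\beta(m)\|_q\le6\int_0^1k(\tau)\,d\tau\le18\int_0^{2/3}k(\tau)\,d\tau.$$
The second inequality holds because $G_\tau=2G_{\tau-1/3}-G_{\tau-2/3}$, so that
$k(\tau)\le2k(\tau-\frac13)+k(\tau-\frac23)$.

Next let $I(\tau):=\int_0^1|G_\tau|^{2q}d\xi$ and $\Psi(\tau):=I(\tau)^{2/q}$. Both functions are
$C^2$; if $I(\tau_0)=0$, then $\Psi$ is a multiple of $(\tau-\tau_0)^4$. Since
$(|G_\tau|^2)''=2|D|^2$, and the powers $q$ and $2/q$ are at least $1$,
$$\Psi''(\tau)\ge4\,I(\tau)^{2/q-1}\int_0^1|G_\tau|^{2q-2}|D|^2d\xi\ge4\,k(\tau)^2.$$
The last step is H\"older's inequality, applied to
$|G_\tau|^q|D|^q=(|G_\tau|^{2q-2}|D|^2)^{q/2}(|G_\tau|^{2q})^{1-q/2}$. By Cauchy--Schwarz and
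Taylor's formula,
$$\|\beta(m')-\beta(m)\|_q^2\le18^2\log3\int_0^1(1-\tau)k(\tau)^2d\tau
\le81\log3\,\bigl(\Psi(1)-\Psi(0)-\Psi'(0)\bigr).$$
As $81\log3<100$, this is \eqref{eq:bary} with $K=10$.
\end{proof}

\subsection{Lower bounds}

We first prove the optimality assertion of Theorem~\ref{thm:sharp}. Configurations like the one
below are familiar from~\cite{JL,NR}. Let $|\cdot|$ be the norm of $\ell_2$, and let $Y_K$ be
$\ell_2$ with the norm
$$\|y\|^2:=(1-K^{-2})\|y\|_\infty^2+K^{-2}|y|^2.$$
Then $\max\{\|y\|_\infty,|y|/K\}\le\|y\|\le|y|$. The parallelogram identity and the convexity of
$\|\cdot\|_\infty^2$ give $K_2(Y_K)\le K$. Put $Y:=Y_K$ and $X:=Y_S^*$, so that $S_2(X)\le S$. The
unit vectors $\mathbf e_i$ have norm $1$ in $X$, and $\|x\|_X\ge|x|$. If $k$ of the coordinates of
$x$ equal $\pm2$, then testing against a sign vector gives
\begin{equation}\label{eq:Xlower}
\|x\|_X\ge\frac{2k}{\sqrt{1+k/S^2}}.
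\end{equation}
Consider simple random walk on $\{-1,1\}^n\subseteq X$. For fixed $t$ and $n\to\infty$, it changes
$t$ distinct coordinates with probability tending to $1$. So $M_2(X)^2\ge t/(1+t/S^2)$ for all
$t$, and $M_2(X)\ge S$.

Next put $r:=n^{1/4}$. For $z\in\{-1,1\}^n$ let $\hat z:=z+r\mathbf e_{i(z)}$, where the indices
$i(z)>n$ are distinct. Define $f(\hat z):=z\in Y$. If $z$ and $w$ differ in $k\ge1$ coordinates,
then $\|z-w\|_Y\le2\sqrt{1+k/K^2}$. Use $\|\hat z-\hat w\|_X\ge r$ when $k\le r$, and
\eqref{eq:Xlower} when $k>r$. This shows that $\|f\|_{\Lip}\le1/(SK)+o(1)$.

Let $F:X\to Y$ be an $L$-Lipschitz extension of $f$. Then $|F(z)-z|\le KLr$. Changing the sign of
$z_i$ changes the coordinate $F_i(z)$ by at most $2L$, so $\E\,z_iF_i(z)\le L$ when $z$ is uniform.
Therefore
$$n=\E\langle z,F(z)\rangle+\E\langle z,z-F(z)\rangle\le nL+\sqrt n\,KLr,$$
and $L\ge1-o(1)$. Thus $e(X,Y)\ge SK$. Together with the upper bounds, this gives all the stated
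equalities.

The lower bound in Theorem~\ref{thm:Lq} is a standard linearization argument. We use the following
theorem of Lindenstrauss (see \cite[Chapter~7]{BL}). If a Lipschitz map $F$ from a Banach space to
a finite-dimensional space is linear on a closed subspace, then its restriction to that subspace
has a linear extension of norm at most $\|F\|_{\Lip}$.

Let $g_1,\dots,g_n\in L_p$ be independent standard Gaussians, and let $\gamma_p:=\|g_1\|_p$. The
map $\sum a_ig_i\mapsto a\in\ell_q^n$ has norm $n^{1/q-1/2}/\gamma_p$, and $\ell_q^n$ is
$1$-complemented in $L_q$. Hence for any $L>e(L_p,L_q)$ this map has a linear extension
$U:L_p\to\ell_q^n$ with $\|U\|\le Ln^{1/q-1/2}/\gamma_p$. Its coordinates are given by functions
$\phi_i\in L_{p/(p-1)}$ with $\E g_i\phi_i=1$. For all signs,
$\|\sum\pm\phi_i\|_{p/(p-1)}\le\|U\|n^{1-1/q}$. By H\"older's and Khintchine's inequalities,
$$n\le\Bigl\|\Bigl(\sum g_i^2\Bigr)^{1/2}\Bigr\|_p\Bigl\|\Bigl(\sum\phi_i^2\Bigr)^{1/2}\Bigr\|_{p/(p-1)}
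\le(1+o(1))\sqrt n\cdot\sqrt2\,\|U\|\,n^{1-1/q}.$$
Letting $n\to\infty$ gives $e(L_p,L_q)\ge\gamma_p/\sqrt2\ge c\sqrt p$.

\section{Markov chains in spaces built on trees}\label{sec:trees}

Let $\T_j$ be the set of words in the letters $\pm1$ of length less than $2^j$, including the
empty word. Let $\Theta_j$ be the set of words of length $2^j$. A \emph{branch}
$\theta\in\Theta_j$ acts on $x\in\C^{\T_j}$ by
$$\theta(x):=\sum_{k=0}^{2^j-1}\theta_{k+1}\,x(\theta_1\cdots\theta_k),
\qquad\text{and we put}\qquad N(x):=\max_{\theta\in\Theta_j}|\theta(x)|.$$
For $0\le i\le J$, the tree $\T_J$ is partitioned into \emph{blocks of level $i$}. These are the
sets $\{uw:w\in\T_i\}$, where the length of $u\in\T_J$ is a multiple of $2^i$. We identify each of
them with $\T_i$. A block $b$ of level $i+1$ is a disjoint union of blocks of level $i$, its
\emph{children}. They are the top half $b^\circ$, and one block $b^v$ below each branch
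$v\in\Theta_i$ of $b^\circ$. For $v,\theta\in\Theta_i$,
\begin{equation}\label{eq:split}
(v\theta)(x|_b)=v(x|_{b^\circ})+\theta(x|_{b^v}).
\end{equation}
Fix $0<\alpha<1/2$. Let $X_{\alpha,J}$ be $\C^{\T_J}$ with the norm
$$\|x\|^2:=\sum_{i=0}^J4^{-\alpha i}\sum_{b\text{ of level }i}N(x|_b)^2,$$
and let $X_\alpha$ be the $\ell_2$ sum of the spaces $X_{\alpha,J}$, $J\ge0$.

For a chain and a form $\omega$ with values in a normed or seminormed space, write
$$\omega^*[s,t]:=\max_{s\le i\le j\le t}\Bigl\|\sum_{r=i}^{j-1}\omega(Z_r,Z_{r+1})\Bigr\|.$$
This is monotone in the interval, and $\omega^*[s,u]\le\omega^*[s,t]+\omega^*[t,u]$. The main work
is the following maximal inequality.

\begin{theorem}\label{thm:tree}
There is a universal constant $C$ such that for every chain, every $X_\alpha$-valued form $\omega$
and every $t\ge1$,
$$\E\,\omega^*[0,t]^2\le C\alpha^{-9}\,t\,\E\|\omega(Z_0,Z_1)\|^2.$$
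\end{theorem}

We will pass from one level to the next. The triangle inequality in \eqref{eq:split} loses a
factor $\sqrt2$ at each level, and we can only afford a factor below $2^\alpha$. We reduce the loss
to $1+\eta$ in two steps. First we treat branches that are chosen at time $0$
(Lemma~\ref{lem:adapted}). Then we treat branches chosen with hindsight
(Lemma~\ref{lem:hindsight}).

\subsection{The killed chain}

Fix a chain and $\lambda\in(0,1)$. Let $T$ be independent of the chain, with
$\Pr(T=s)=\lambda(1-\lambda)^s$ for $s\ge0$. The law of $(Z_0,\dots,Z_T)$ is invariant under
reversal. If $\tau$ is a stopping time of the chain, then on $\{\tau\le T\}$ the path
$(Z_\tau,\dots,Z_T)$ is a fresh copy of the killed chain, started at $Z_\tau$. We abbreviate
$$\omega^*:=\omega^*[0,T],\qquad
\En(\omega):=\E\sum_{s<T}\|\omega(Z_s,Z_{s+1})\|^2=\frac{1-\lambda}\lambda\,\E\|\omega(Z_0,Z_1)\|^2.$$
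Let $\langle\cdot,\cdot\rangle$ be the inner product of $L_2(\pi)$, and let $\E_x$ denote
expectation given $Z_0=x$. The operator $Rh(x):=\E_xh(Z_T)$ has non-negative entries. It is
self-adjoint and positive definite, and $R^{-1}=\mathrm{Id}+\frac{1-\lambda}\lambda(\mathrm{Id}-P)$.
For $\mu,\phi:\Omega\to[0,\infty)$ put
$$I(\mu):=\langle\mu,R\mu\rangle,\qquad
[\phi]:=\sup\{\langle\mu,\phi\rangle:\ \mu\ge0,\ I(\mu)\le1\}.$$
The following facts are elementary potential theory.

\begin{lemma}\label{lem:potential}
Let $\omega$ be a $\C$-valued form, and let $\phi:\Omega\to[0,\infty)$. Then
\begin{enumerate}
\item[(a)] $\|\omega^*\|_2\le5\,\En(\omega)^{1/2}$;
\item[(b)] the function $\Phi(x):=\E_x\omega^*$ satisfies $[\Phi]\le5\sqrt2\,\En(\omega)^{1/2}$;
\item[(c)] $\|\max_{s\le T}\phi(Z_s)\|_2\le8\,[\phi]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Condition on $T=t$. With $\bar\omega$ as in Lemma~\ref{lem:path}, the sums
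$M_k:=\sum_{s<k}(\omega(Z_s,Z_{s+1})-\bar\omega(Z_s))$ form a martingale, and
$\E|M_t|^2\le t\,\E|\omega(Z_0,Z_1)|^2$. Apply \eqref{eq:fb} to each subinterval of $[0,t]$. This
gives $\omega^*\le(F+F')/2$, where
$$F:=\max_{s<t}|\omega(Z_s,Z_{s+1})|+2\max_{k\le t}|M_k|$$
and $F'$ is the same function of the reversed path. By Doob's inequality,
$\E F^2\le25\,t\,\E|\omega(Z_0,Z_1)|^2$. Now average over $t$.

(b) Let $\mu\ge0$ and $L:=\sum_{s\le T}\mu(Z_s)$. The Markov property gives
$\E L^2\le2\lambda^{-2}I(\mu)$, and also
$$\lambda^{-1}\langle\mu,\Phi\rangle=\E\sum_{s\le T}\mu(Z_s)\,\omega^*[s,T]\le\E(L\,\omega^*).$$
Apply Cauchy--Schwarz and (a).

(c) Among real functions $u\ge\phi$, choose the one that minimizes
$\langle u,R^{-1}u\rangle=\|u\|_2^2+\frac12\En(\nabla u)$. Varying one value of $u$ shows that
$\mu:=R^{-1}u$ is non-negative and vanishes where $u>\phi$. Hence
$I(\mu)=\langle\mu,u\rangle=\langle\mu,\phi\rangle\le[\phi]\,I(\mu)^{1/2}$, that is,
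$\langle u,R^{-1}u\rangle\le[\phi]^2$. Since $\max_{s\le T}\phi(Z_s)\le u(Z_0)+(\nabla u)^*$,
part (a) bounds the left side of (c) by $\|u\|_2+5\,\En(\nabla u)^{1/2}\le\sqrt{51}\,[\phi]$.
\end{proof}

\subsection{Two recursions}

Fix an $X_{\alpha,J}$-valued form $\omega$ and $\eta\in(0,1)$. For a block $b$, let $\omega_b$ be
the restriction of $\omega$ to the coordinates in $b$, measured by $N$. Define
$$\phi_b(x):=\max_\theta\E_x(\theta\circ\omega_b)^*,$$
where $\theta$ ranges over the branches of $b$, and put
$$g(b):=\En(\omega_b)^{1/2},\qquad k(b):=[\phi_b],\qquad m(b):=\|\omega_b^*\|_2.$$
In $m(b)$ the branch may depend on the whole path, whereas in $k(b)$ it depends only on the
starting point.

In the next two lemmas, $b$ has level at least $1$, and $b'$ ranges over its children. For a
branch $v$ of $b^\circ$ we write $\omega_v:=v\circ\omega_{b^\circ}$. This is a scalar form, and
$|\omega_v|\le N(\omega_{b^\circ})$.

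\begin{lemma}\label{lem:adapted}
$\displaystyle k(b)\le\sqrt{1+\eta}\,\Bigl(\sum_{b'}k(b')^2\Bigr)^{1/2}+10\,\eta^{-1/2}g(b^\circ)$.
\end{lemma}

\begin{proof}
Let $\mu\ge0$ satisfy $I(\mu)\le1$. For each $x$, choose a branch attaining $\phi_b(x)$, and let
$v(x)$ be its first half. Let $\mu_v$ be the restriction of $\mu$ to $\{x:v(x)=v\}$. By
\eqref{eq:split},
\begin{equation}\label{eq:first}
\phi_b(x)\le\E_x\omega_v^*+\phi_{b^v}(x)\qquad\text{for }v=v(x).
\end{equation}
Put $\rho_v:=R\mu_v$ and $\rho:=R\mu=\sum_v\rho_v$. Say that $v$ is \emph{heavy} on the set
$$H_v:=\{x:\rho_v(x)>\eta\,\rho(x)\}.$$
Each state lies in at most $1/\eta$ of these sets. Let $\tilde\omega_v(x,y):=\omega_v(x,y)$ if
$x\in H_v$ or $y\in H_v$, and $\tilde\omega_v(x,y):=0$ otherwise. Then $\tilde\omega_v$ is a form,
and
\begin{equation}\label{eq:heavy}
\sum_v\En(\tilde\omega_v)\le\frac2\eta\,g(b^\circ)^2.
\end{equation}
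Let $\tau_v:=\inf\{s\ge0:Z_s\notin H_v\}$, and define
$Q_vh(x):=\E_x[\1_{\{\tau_v\le T\}}h(Z_{\tau_v})]$. Up to time $\tau_v$, the forms $\omega_v$ and
$\tilde\omega_v$ agree along the path. Splitting the path at that time gives
\begin{equation}\label{eq:second}
\E_x\omega_v^*\le\E_x\tilde\omega_v^*+Q_v\phi_{b^\circ}(x).
\end{equation}

Define $\nu_v\ge0$ by requiring $\langle\nu_v,h\rangle=\langle\mu_v,Q_vh\rangle$ for all $h$. This
is the balayage of $\mu_v$ onto the complement of $H_v$, and it vanishes on $H_v$. We claim that
\begin{equation}\label{eq:balayage}
R\nu_v\le\min\{\rho_v,\eta\rho\}.
\end{equation}
For $h\ge0$ we have $Q_vRh(x)=\E_x[\1_{\{\tau_v\le T\}}h(Z_T)]\le Rh(x)$, with equality if $h$
vanishes on $H_v$. Since $R$ is self-adjoint,
$$\langle R\nu_v,h\rangle=\langle\mu_v,Q_vRh\rangle\le\langle\mu_v,Rh\rangle=\langle\rho_v,h\rangle
\qquad(h\ge0).$$
So $R\nu_v\le\rho_v$. In particular, $R\nu_v\le\eta\rho$ off $H_v$. Since $Q_vh$ depends only on
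the values of $h$ off $H_v$, it follows that $R\nu_v=Q_vR\nu_v\le\eta\,Q_vR\mu\le\eta\rho$
everywhere. This proves \eqref{eq:balayage}.

Let $\nu:=\sum_v\nu_v$. By \eqref{eq:balayage} we have $R\nu\le R\mu$, and for every $v$,
$$R\nu+\rho_v\le\eta\rho+\sum_{w\ne v}\rho_w+\rho_v=(1+\eta)\rho.$$
Using self-adjointness again, $I(\nu)\le\langle\nu,R\mu\rangle=\langle\mu,R\nu\rangle$. We arrive
at the key estimate:
\begin{equation}\label{eq:key}
I(\nu)+\sum_vI(\mu_v)\le\sum_v\langle\mu_v,R\nu+\rho_v\rangle\le(1+\eta)I(\mu)\le1+\eta.
\end{equation}

By \eqref{eq:first}, \eqref{eq:second} and Lemma~\ref{lem:potential}(b),
$$\langle\mu,\phi_b\rangle\le5\sqrt2\sum_v\En(\tilde\omega_v)^{1/2}I(\mu_v)^{1/2}
+k(b^\circ)\,I(\nu)^{1/2}+\sum_vk(b^v)\,I(\mu_v)^{1/2}.$$
Apply Cauchy--Schwarz to the first sum, using \eqref{eq:heavy} and
$\sum_vI(\mu_v)\le I(\mu)\le1$. Apply it to the remaining terms together, using \eqref{eq:key}.
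The lemma follows.
\end{proof}

\begin{lemma}\label{lem:hindsight}
$\displaystyle m(b)\le(1+\eta)\Bigl(\sum_{b'}m(b')^2\Bigr)^{1/2}+3\,g(b^\circ)+192\,\eta^{-2}k(b^\circ)$.
\end{lemma}

\begin{proof}
Write $W_v[s,t]:=\omega_{b^v}^*[s,t]$ and $W_v:=W_v[0,T]$. By \eqref{eq:split},
$\omega_b^*\le\max_v(\omega_v^*+W_v)$. The sum of two numbers is their maximum plus their minimum,
and $\omega_v^*\le\omega_{b^\circ}^*$. Therefore
\begin{equation}\label{eq:maxmin}
\omega_b^*\le\Bigl(\sum_{b'}(\omega_{b'}^*)^2\Bigr)^{1/2}+Y,
\qquad\text{where}\quad Y:=\max_v\min\{\omega_v^*,W_v\}.
\end{equation}
To estimate $Y$, put $\delta:=\eta^2/24$ and
$$\Delta:=\max_{s<T}N(\omega_{b^\circ}(Z_s,Z_{s+1})),\qquad
\Gamma:=\max_{s\le T}\phi_{b^\circ}(Z_s),$$
with $\Delta=0$ if $T=0$. Then $\|\Delta\|_2\le g(b^\circ)$. By Lemma~\ref{lem:potential}(c),
$\|\Gamma\|_2\le8\,k(b^\circ)$.

Fix $y>0$. Let $\sigma_v$ be the least $s$ with $W_v[0,s]>y/2$. This is a stopping time, and
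$\{\sigma_v\le T\}=\{W_v>y/2\}$. Consider the event
$$A_v:=\bigl\{\sigma_v\le T,\ \ \phi_{b^\circ}(Z_{\sigma_v})\le\delta y,\ \
\omega_v^*[\sigma_v,T]>y/3\bigr\}.$$
The strong Markov property, the definition of $\phi_{b^\circ}$ and Markov's inequality give
$\Pr(A_v)\le3\delta\Pr(W_v>y/2)$. Let $\sigma_v'$ be the greatest $s\le T$ with $W_v[s,T]>y/2$, if
there is one. Let $A_v'$ be the event that $\sigma_v'$ exists,
$\phi_{b^\circ}(Z_{\sigma_v'})\le\delta y$ and $\omega_v^*[0,\sigma_v']>y/3$. This is the event
$A_v$ for the reversed path, so $\Pr(A_v')=\Pr(A_v)$.

Suppose that $Y>y$, and choose $v$ with $W_v>y$ and $\omega_v^*>y$. Then $1\le\sigma_v\le T$, and
$$W_v[\sigma_v-1,T]\ge W_v-W_v[0,\sigma_v-1]>y/2.$$
So $\sigma_v'\ge\sigma_v-1$. The intervals $[0,\sigma_v']$ and $[\sigma_v,T]$ therefore cover all
but at most one step of the path, and
$$y<\omega_v^*\le\omega_v^*[0,\sigma_v']+\Delta+\omega_v^*[\sigma_v,T].$$
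If moreover $\Delta\le y/3$ and $\Gamma\le\delta y$, then $A_v$ or $A_v'$ occurs. We conclude that
$$\Pr(Y>y)\le\Pr(\Delta>y/3)+\Pr(\Gamma>\delta y)+6\delta\sum_v\Pr(W_v>y/2).$$
Multiply by $2y$ and integrate over $y>0$:
$$\E Y^2\le9\,g(b^\circ)^2+64\,\delta^{-2}k(b^\circ)^2+\eta^2\sum_vm(b^v)^2.$$
Together with \eqref{eq:maxmin}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
The inequality passes to $\ell_2$ sums, so we may assume that $\omega$ takes values in
$X_{\alpha,J}$. Let $g_i,k_i,m_i$ be the $\ell_2$ norms of $g(b),k(b),m(b)$ over the blocks of
level $i$. Blocks of level $0$ are single points, so Lemma~\ref{lem:potential} gives
$k_0\le5\sqrt2\,g_0$ and $m_0\le5g_0$. Every block of level $i<J$ is a child of exactly one block
of level $i+1$. The two recursions and Minkowski's inequality therefore give
$$k_{i+1}\le(1+\eta)k_i+10\,\eta^{-1/2}g_i,\qquad
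m_{i+1}\le(1+\eta)m_i+3g_i+192\,\eta^{-2}k_i.$$
Choose $\eta:=2^{\alpha/2}-1$, and write $|a|_\alpha:=(\sum_{i\le J}4^{-\alpha i}a_i^2)^{1/2}$.
Since $2^{-\alpha}(1+\eta)=2^{-\alpha/2}$,
\begin{align*}
(1-2^{-\alpha/2})\,|k|_\alpha&\le(5\sqrt2+10\,\eta^{-1/2})\,|g|_\alpha,\\
(1-2^{-\alpha/2})\,|m|_\alpha&\le8\,|g|_\alpha+192\,\eta^{-2}\,|k|_\alpha.
\end{align*}
Both $\eta$ and $1-2^{-\alpha/2}$ have order $\alpha$, so
$|m|_\alpha\le C'\alpha^{-9/2}|g|_\alpha$ with $C'$ universal. By the definition of the norm,
$|g|_\alpha^2=\En(\omega)$ and $\E(\omega^*)^2\le|m|_\alpha^2$.

Finally, take $\lambda=1/(t+1)$. Then $\En(\omega)=t\,\E\|\omega(Z_0,Z_1)\|^2$ and
$\Pr(T\ge t)\ge1/3$. As $T$ is independent of the chain, $\E\,\omega^*[0,t]^2\le3\,\E(\omega^*)^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}

We use two standard properties of complex interpolation \cite[Theorems~4.1.2 and~5.1.2]{BerghL}.
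An operator with norms $A_0$ and $A_1$ at the endpoints has norm at most $A_0^{1-\zeta}A_1^\zeta$
between the interpolation spaces of parameter $\zeta$. Also,
$[L_{p_0}(E_0),L_{p_1}(E_1)]_\zeta=L_p([E_0,E_1]_\zeta)$ isometrically, where
$1/p=(1-\zeta)/p_0+\zeta/p_1$ and $p_0,p_1<\infty$. We apply them to the linear operator
$$\Sigma_tu:=\sum_{s<t}\frac{u(Z_s,Z_{s+1})-u(Z_{s+1},Z_s)}2 .$$
It acts on vector-valued functions $u$ on $\Omega\times\Omega$, equipped with the law of
$(Z_0,Z_1)$, and $\Sigma_t\nabla f=f(Z_t)-f(Z_0)$. Antisymmetrization is a contraction on $L_p$,
by reversibility.

\medskip\noindent(a) The operator $\Sigma_t$ has norm at most $t$ on $L_1(X_\alpha)$. By
Theorem~\ref{thm:tree}, its norm on $L_2(X_\alpha)$ is $O(\alpha^{-9/2}\sqrt t)$. Hence its norm on
$L_p(X_\alpha)$ is $O(\alpha^{-9/2}t^{1/p})$, and $X_\alpha$ has Markov type $p$ for all
$p\in[1,2]$.

Let $n=2^J$, let $\theta\in\Theta_J$ be uniformly random, and put
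$$x_\theta:=\sum_{k=0}^{n-1}\theta_{k+1}\,\mathbf e_{\theta_1\cdots\theta_k}\in X_{\alpha,J}.$$
The summands are martingale differences. Each has norm at most $(1-4^{-\alpha})^{-1/2}$, since a
word lies in exactly one block of each level. If $X_\alpha$ had an equivalent norm with modulus of
smoothness of power type $q$, then repeated use of \eqref{eq:onestep} would give
$\E\|x_\theta\|^q=O(n)$. But $\theta(x_\theta)=n$, and the functional $\theta$ has norm at most
$n^\alpha$ on $X_{\alpha,J}$. So $\|x_\theta\|\ge n^{1-\alpha}$. This is a contradiction when
$\alpha<1-1/q$.

\medskip\noindent(b) Fix $\zeta\in(0,1)$, put $F_J:=[X_{1/4,J},\ell_2(\T_J)]_\zeta$, and let $X$ be
the $\ell_2$ sum of the spaces $F_J$. On $L_2(X_{1/4,J})$ the operator $\Sigma_t$ has norm at most
$C_0\sqrt t$, with $C_0$ universal. On $L_2(\ell_2)$ it has norm at most $\sqrt t$, by
Lemma~\ref{lem:path}. Hence $M_2(X)\le C_0^{1-\zeta}$, which is at most $1+\e$ when $\zeta$ is
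close to $1$.

The unit vectors have norms bounded independently of $J$ at both endpoints, and hence in $F_J$.
The functional $\theta$ has norm at most $n^{1/4}$ on $X_{1/4,J}$ and $n^{1/2}$ on $\ell_2(\T_J)$.
Therefore
$$\|x_\theta\|_{F_J}\ge n^{1/2+(1-\zeta)/4}.$$
As in (a), this rules out an equivalent norm with modulus of smoothness of power type $2$.\qed

\section{Discussion and open problems}\label{sec:discussion}

\begin{enumerate}
\item Theorem~\ref{thm:sharp} is optimal as a function of $S_2(X)$ and $K_2(Y)$, but we have not
found the exact values of $M_2(L_p)$ and $e(L_p,L_q)$. Simple random walk on the cube spanned by
the Rademacher functions gives $M_2(L_p)\ge\gamma_p$. So for large $p$ a factor of about $\sqrt e$
remains between the two bounds on $M_2(L_p)$.

\item Theorem~\ref{thm:tree} gives spaces with $M_2(X)\le M$ that cannot be renormed to be smooth
of any power type above $1+O(M^{-2/9})$. What is the best power type that can be guaranteed from
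the bound $M_2(X)\le M$? We have made no attempt to optimize the exponent $2/9$.

\item Among Banach spaces, Markov type $2$ lies strictly between smoothness of power type $2$ (up
to renorming) and Rademacher type $2$. The first strictness is Theorem~\ref{thm:converse}, and the
second follows from~\cite{james-type,openai-type}. Is there a description of Markov type $2$ in
terms of renormings? A metric characterization of smoothness of power type $p$ must, in any case,
use a different invariant.

\item The spaces $X_\alpha$ have maximal Markov type $2$ in the sense of~\cite{NPSS}. We do not
know whether every Banach space of Markov type $2$ has this property.
\end{enumerate}

\end{document}
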